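\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\kb}{\overline{k}}
\newcommand{\tp}{\tilde{\pi}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Zb}{\overline{\mathcal{Z}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\MT}{\mathsf{MT}}
\newcommand{\be}{\mathbf{e}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
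\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\title[Mixed Tate motives and multizeta values]{On mixed Tate motives and multizeta values in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we determine which $t$-motives have Thakur's multizeta values as their periods. They are exactly the mixed Tate motives over $\mathbb{F}_q[\theta]$ that are split at infinity and satisfy Griffiths transversality. This is the function field analogue of Brown's theorem on mixed Tate motives over $\mathbb{Z}$, and it extends to alternating multizeta values. As applications, we explain Todd's dimension formula by extension groups, prove a cyclotomic version at every level up to a bounded power of Frobenius, and answer the analogue of a question of Ihara at every finite place.
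\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Multizeta values in positive characteristic}
Fix a finite field $\Fq$ of characteristic $p$. Put $A=\Fq[\theta]$, $k=\Fq(\theta)$ and $k_\infty=\Fq((1/\theta))$, and write $A_+$ for the set of monic polynomials. We work in the completion $\mathbb{C}_\infty$ of an algebraic closure of $k_\infty$. It contains the algebraic closure $\kb$ of $k$ and the Carlitz period $\tp$.

For $N\in A_+$ and $m\geq1$, we say that a function $\varphi:A_+\to\kb$ has \emph{level $(N,m)$} if $\varphi(a)$ depends only on $a$ modulo $N$ and on $\deg a$ modulo $m$. Given such functions $\varphi_1,\dots,\varphi_r$ and an index $\fs=(s_1,\dots,s_r)\in\mathbb{Z}_{>0}^r$ of weight $\wt(\fs)=s_1+\cdots+s_r$, we set
\[
\zeta_A(\fs;\boldsymbol{\varphi}):=\sum_{\substack{a_1,\dots,a_r\in A_+\\ \deg a_1>\cdots>\deg a_r}}\frac{\varphi_1(a_1)\cdots\varphi_r(a_r)}{a_1^{s_1}\cdots a_r^{s_r}}\in\mathbb{C}_\infty .
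\]
Let $\Zb_{N,m}$ be the $\kb[\tp^{\pm1}]$-module spanned by $1$ and these values. For level $(1,1)$ it is spanned by Thakur's multizeta values (MZVs) \cite{Th04}, and for level $(1,q-1)$ by Harada's alternating multizeta values (AMZVs) \cite{H21}. Level $(N,1)$ gives the multiple Dirichlet $L$-values and Hurwitz values modulo $N$.

Anderson and Thakur \cite{AT09} realized MZVs as periods of explicit iterated extensions of tensor powers of the Carlitz motive. Thakur \cite{Th10} showed that MZVs span an algebra, and Chang \cite{C14} showed that this algebra is graded by weight. Lower bounds for dimensions in fixed depth were found by Chang \cite{C16} and by Chen and Harada \cite{CH21}. After the upper bound of Ngo Dac \cite{ND21}, the dimension conjecture of Todd \cite{To18} was settled as follows.

\begin{thm}[\cite{CCM23}, \cite{IKLNP24}]\label{Thm:Todd}
The dimension of the $k$-span of the MZVs of weight $w$ is the coefficient of $x^w$ in
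\begin{equation}\label{Eq:Todd}
\frac{1-x^q}{1-m(x+\cdots+x^{q-1})-x^q}
\end{equation}
with $m=1$. By \cite{IKLNP24}, the same holds for AMZVs with $m=q-1$.
\end{thm}

More recently, a coaction on the algebra of MZVs \cite{Mi26, Ts26} and a polynomial basis of it \cite{L26} have been found. These results describe the algebra from the inside. They do not say which motives it comes from, and the motives of \cite{AT09} are defined only by explicit matrices. Joshi \cite{J13} constructed a Tannakian category that contains them. Gazda \cite{Ga24} introduced integral motivic cohomology for $t$-motives, and Gazda and Maurischat \cite{GM22} computed it for the $n$-th Carlitz twist. Its rank is $n$ or $n-1$, which is too large to account for (\ref{Eq:Todd}).

The purpose of this paper is to find the missing condition, and so to characterize the motives of MZVs intrinsically.

\subsection{Statement of the main theorem}
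Put $\ep=t-\theta$. A $t$-motive $M$ is a free module with a Frobenius-semilinear operator $\tau$ whose matrix is invertible away from $\ep=0$. The Carlitz motive $C$ has matrix $(\ep)$ and period $\tp$, and the \emph{twists} of $M$ are the motives $M\otimes C^{\otimes n}$ with $n\in\mathbb{Z}$. We write $\overline{M}$ for the extension of scalars of $M$ to $\kb(t)$; this records its isogeny class over $\kb$.

Let $\lambda_N$ generate the $N$-torsion of the Carlitz module, and put $\mathcal{O}_{N,m}=\FF_{q^m}[\theta,\lambda_N]$. A $t$-motive over this ring has good reduction at all finite places. We consider three conditions on it, which are made precise in Definition~\ref{Def:MT}.
\begin{itemize}
\item It is \emph{mixed Tate} if it is an iterated extension of tensor powers of $C$, ordered by weight, with the same Hodge polygon as their direct sum.
\item It is \emph{split at infinity} if it and its Galois conjugates are uniformizable already over $\FF_{q^m}k_\infty(\tp)$. Over $\mathbb{Q}$ this condition would be empty, since $\mathbb{R}(2\pi i)=\mathbb{C}$.
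\item For $N=1$, it is \emph{transversal} if $\nabla_jM\subset\ep^{-j}M$ for $0<j<q$. Here the $\nabla_j$ are the divided powers of the canonical connection in the variable $\theta$ for which $\tau(M)$ is horizontal. This is Griffiths transversality.
\end{itemize}
The first two conditions correspond to those imposed on extensions in \cite{GM22}. The third is the missing one. The \emph{Anderson--Thakur motives of level $(1,m)$} are recalled in \S\ref{Sec:AT}; for $m=1$ and $m=q-1$ they are the motives attached to MZVs and AMZVs. Our main result, restated as Theorem~\ref{Thm:Main}, is the following.

\begin{thm}\label{Thm:Main_Intro}
For a uniformizable $t$-motive $M$ over $\kb$, the following are equivalent.
\begin{enumerate}
\item All periods of $M$ lie in $\Zb_{1,m}$.
\item $\overline{M}$ is a subquotient of $\overline{M'}$ for a direct sum $M'$ of twists of Anderson--Thakur motives of level $(1,m)$.
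\item $\overline{M}\cong\overline{M_0}$ for a mixed Tate motive $M_0$ over $\FF_{q^m}[\theta]$ that is split at infinity and transversal.
\end{enumerate}
\end{thm}

The motives $M_0$ in (3) form a Tannakian category $\MT_m$ over $\Fq(t)$. Thus $\MT_1$ is generated by the motives of MZVs, and its ring of periods is exactly $\Zb_{1,1}$. Its extension groups explain the shape of Theorem~\ref{Thm:Todd}.

\begin{cor}\label{Cor:Ext}
For $n\geq1$, the $\Fq(t)$-dimension $h_n$ of $\Ext^1_{\MT_m}(C^{\otimes n},\mathbf{1})$ is $m\lceil n/q\rceil-1$ if $q-1$ divides $n$, and $m\lceil n/q\rceil$ otherwise. The series (\ref{Eq:Todd}) equals
\[
\frac{1}{1-x^{q-1}}\cdot\frac{1}{1-\sum_{n\geq1}h_nx^n}.
\]
\end{cor}

At an arbitrary level we drop transversality and allow $p$-power roots. Let $\cP_{N,m}$ be the $\kb$-algebra generated by the periods of all mixed Tate motives over $\mathcal{O}_{N,m}$ that are split at infinity.

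\begin{thm}\label{Thm:Level}
For every level $(N,m)$ there is an integer $\nu\geq0$ such that the $q^\nu$-th power map sends $\cP_{N,m}$ into $\Zb_{N,m}$ and sends $\Zb_{N,m}$ into $\cP_{N,m}$. In particular, these two algebras have the same perfect closure.
\end{thm}

There is also a statement on the Galois side.

\begin{thm}\label{Thm:Ihara}
Let $v\in\Fq[t]$ be monic and irreducible, $\fp=v(\theta)$ and $n\geq1$. Let $\mathfrak{K}_n$ be the field cut out by the Galois representations modulo $v^n$ of all Anderson--Thakur motives of level $(1,1)$. Then $\mathfrak{K}_n$ is the maximal pro-$p$ extension of $k(\lambda_\fp)$ that is unramified outside $\fp$ and completely split above $\infty$.
\end{thm}

These results are modelled on the theory of real MZVs. Zagier's conjectural dimensions have the generating series $(1-x^2)^{-1}(1-x^3-x^5-\cdots)^{-1}$. It is built from the extension groups of mixed Tate motives over $\mathbb{Z}$ just as in Corollary~\ref{Cor:Ext}; see \cite{DG05}. Brown \cite{B12} proved two statements: Hoffman's values span all MZVs, and the motives of MZVs generate all mixed Tate motives over $\mathbb{Z}$. The analogue of the first is in \cite{ND21}, and Theorem~\ref{Thm:Main_Intro} gives the analogue of the second. Our implication from (1) to (3) would classically require Grothendieck's period conjecture.

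The cyclotomic version of Brown's theorem was proved by Deligne \cite{D10} for certain small levels, and by work of Goncharov \cite{G01} it fails for prime levels $\geq5$. Theorem~\ref{Thm:Level} shows that over function fields any such failure is purely inseparable. Theorem~\ref{Thm:Ihara} is the counterpart of Ihara's question \cite{AI88}, which asks whether the pro-$\ell$ fundamental group of $\mathbb{P}^1\setminus\{0,1,\infty\}$ cuts out the maximal pro-$\ell$ extension of $\mathbb{Q}(\mu_\ell)$ unramified outside $\ell$.

The paper is arranged as follows. After fixing notation in \S\ref{Sec:Not}, we define the three conditions in \S\ref{Sec:Mot}. In \S\ref{Sec:NF} we show that a motive which is split at infinity has a matrix of small degree in $\theta$, and that it is transversal exactly when this matrix is a polynomial in $\theta^q$. In \S\ref{Sec:AT} we review deformation series and their special values. In \S\ref{Sec:Main} we show that each factor $\theta^q$ can be absorbed into a deformation series, and we deduce the main theorem. The three applications are proved in \S\ref{Sec:App}. None of the proofs uses Theorem~\ref{Thm:Todd}.

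\section{Preliminaries}

\subsection{Notations}\label{Sec:Not}
A level $(N,m)$ is fixed throughout.
\begin{itemize}
\setlength{\leftskip}{1.0cm}
\item[$|\cdot|=$] the absolute value of $\mathbb{C}_\infty$ with $|\theta|=q$.
\item[$\rho=$] $|\tp|=q^{q/(q-1)}$.
\item[$A_{d+}=$] the set of monic polynomials of degree $d$.
\item[$L_i=$] $\prod_{j=1}^{i}(\theta-\theta^{q^j})$.
\item[$D_i=$] $\prod_{j=0}^{i-1}(\theta^{q^i}-\theta^{q^j})$.
\item[$\Gamma_{n+1}=$] $\prod_iD_i^{n_i}$, where the $n_i$ are the digits of $n$ in base $q$.
\item[$C_a=$] the Carlitz action of $a\in A$, with $C_\theta(x)=\theta x+x^q$.
\item[$\lambda=$] $\lambda_N$. We have $|\lambda|<\rho$. If $N=1$, then $\lambda=0$ and $\lambda^0=1$.
\item[$\FF=$] $\FF_{q^m}$.
\item[$\mathcal{O}=$] $\FF[\theta,\lambda]$. Its fraction field $E$ is Galois over $k$.
\item[$K=$] $\FF k_\infty(\tp)=\FF k_\infty((-\theta)^{1/(q-1)})$. It contains the closure $\widehat{E}$ of $E$.
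\item[$\bF=$] $\Fq(t)$. For an $\Fq[t]$-module $V$ we put $V_\bF=V\otimes_{\Fq[t]}\bF$.
\item[$R=$] $\mathcal{O}[t]_\bF$. If $N=1$, then $R=\FF(t)[\theta]$.
\item[$K\langle t\rangle=$] the Tate algebra over $K$, and similarly for other complete fields.
\item[$\mathbb{T}=$] $\mathbb{C}_\infty\langle t\rangle$, with the Gauss norm $\|\cdot\|$, extended multiplicatively to $\mathbb{T}_\bF$.
\item[$f^{(n)}=$] the Frobenius twist $\sum_ia_i^{q^n}t^i$ of $f=\sum_ia_it^i$.
\item[$\Sigma(f)=$] $\sum_{i\geq0}f^{(i)}$, for $f\in\mathbb{T}_\bF$ with $\|f\|<1$.
\item[$\Omega=$] $(-\theta)^{-q/(q-1)}\prod_{i\geq1}(1-t/\theta^{q^i})\in K\langle t\rangle^\times$.
\item[$\Omega_0=$] $\Omega^{(-1)}=\ep\Omega$.
\end{itemize}
We have $\|\Omega\|=\rho^{-1}$ and $\Omega^{(i)}(\theta)=1/(\tp L_i)$ for $i\geq0$. For a matrix $Z$, we write $Z^{[\nu]}$ for the matrix of $q^\nu$-th powers of its entries. This operation respects products and commutes with Frobenius twisting.

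\subsection{Mixed Tate motives and Griffiths transversality}\label{Sec:Mot}
We use Anderson's $t$-motives \cite{A86}, without requiring them to be effective or abelian.

\begin{defn}
Let $B$ be a ring with $A\subset B\subset\kb$. A \emph{$t$-motive} over $B$ is a free $B[t]$-module $M$, with basis $\be=(e_1,\dots,e_r)$, together with an additive map $\tau:M\to M[\ep^{-1}]$ such that $\tau(fx)=f^{(1)}\tau(x)$ and
\[
\tau\be=\be\Phi,\qquad \Phi\in\GL_r(B[t,\ep^{-1}]).
\]
It is \emph{uniformizable} if $X=\Phi X^{(1)}$ has a solution $X\in\Mat_r(\mathbb{T}_\bF)$ with $\det X\neq0$. We call $X$ a \emph{fundamental matrix}.
\end{defn}

Morphisms and subquotients of the spaces $\overline{M}=M\otimes_{B[t]}\kb(t)$ are always required to respect $\tau$. Tensoring with $C^{\otimes n}$ multiplies $\Phi$ by $\ep^n$ and $X$ by $\Omega_0^n$.

The elements of the fraction field of $\mathbb{T}$ fixed by Frobenius twisting are those of $\bF$ \cite[Lem.~3.3.2]{P08}. Hence the solutions of $x=\Phi x^{(1)}$ form an $\bF$-space of dimension at most $r$, the matrix $X$ is unique up to right multiplication by $\GL_r(\bF)$, and $\det X\in\kb^\times\bF^\times\Omega_0^{\mathbb{Z}}$. The columns of $X^{(1)}$ satisfy the equation in the following theorem.

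\begin{thm}[{\cite[Thm.~3.1.1, Prop.~3.1.3]{ABP04}}]\label{Thm:ABP}
Let $\Phi\in\Mat_r(\kb[t])$ have determinant $c\ep^n$ with $c\in\kb^\times$, and let $\psi\in\Mat_{r\times1}(\mathbb{T})$ satisfy $\psi^{(-1)}=\Phi\psi$. Then $\psi$ is entire. For every row $\mathbf{c}$ over $\kb$ with $\mathbf{c}\psi(\theta)=0$, there is a row $\mathbf{f}$ over $\kb[t]$ with $\mathbf{f}(\theta)=\mathbf{c}$ and $\mathbf{f}\psi=0$.
\end{thm}

Applying this to a twist of $M$, we see that $X^{(1)}$ is regular and invertible at $t=\theta$. The \emph{periods} of $M$ are the entries of $X^{(1)}(\theta)^{-1}$. Let $\cP(M)$ be the $\kb[\tp^{\pm1}]$-algebra that they generate. It is also generated by the entries of $X^{(1)}(\theta)$, since the determinant lies in $\kb^\times\tp^{\mathbb{Z}}$. It depends only on $\overline{M}$. Indeed, if fundamental matrices satisfy $X=PX'$ with $P\in\GL_r(\kb(t))$, then $P^{(1)}$ is regular and invertible at $\theta$.

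Given integers $w_1\geq\cdots\geq w_r$, called \emph{weights}, we put
\[
n_{ij}=w_j-w_i,\qquad D=\diag(\ep^{w_i}),\qquad \Delta=\diag(\Omega_0^{w_i}),
\]
so that $\Delta=D\Delta^{(1)}$. We call a matrix $Z$ \emph{unipotent} if $Z_{ij}=\delta_{ij}$ whenever $n_{ij}\leq0$. Conditions on the entries of a unipotent matrix will always refer to the entries with $n_{ij}>0$. Note that $(D^{-1}ZD)_{ij}=\ep^{n_{ij}}Z_{ij}$.

Only isogeny classes matter to us, so we regard a $t$-motive over $\mathcal{O}$ as an $R$-module. Suppose that $N=1$. Let $\partial_j$ be the $\FF(t)$-linear hyperderivative of order $j$ in $\theta$, so that $\partial_j\ep^a=(-1)^j\binom{a}{j}\ep^{a-j}$. For $0\leq j<q$, define $\nabla_j$ on $M[\ep^{-1}]$ by
\[
\nabla_j\Bigl(\sum_if_i\,\tau e_i\Bigr)=\sum_i\partial_j(f_i)\,\tau e_i .
\]
This does not depend on $\be$, because $\tau(\be P)=(\tau\be)P^{(1)}$ and $\partial_j$ is linear over $\FF(t)[\theta^q]$.

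\begin{defn}\label{Def:MT}
Let $M$ be a $t$-motive over $\mathcal{O}$.
\begin{enumerate}
\item $M$ is \emph{mixed Tate} if, for some weights, it has an $R$-basis in which $\Phi=DU$ with $U$ unipotent over $R$. Such a basis is called \emph{adapted}.
\item $M$ is \emph{split at infinity} if, for every $\sigma\in\Gal(E/k)$, the equation $X=\sigma(\Phi)X^{(1)}$ has a solution in $\GL_r(K\langle t\rangle_\bF)$.
\item If $N=1$, then $M$ is \emph{transversal} if $\ep^j\nabla_jM\subset M$ for $0<j<q$.
\end{enumerate}
\end{defn}

Every matrix $DU$ as in (1) defines a mixed Tate motive, since denominators in $\Fq[t]$ can be removed by rescaling the basis.

\begin{rem}
Among block triangular matrices with diagonal $D$, the matrices $DU$ are those with the same elementary divisors at $\ep$ as $D$. Thus (1) says that the extensions are regulated in the sense of \cite{Ga24}, a notion that goes back to Pink. Condition (3) says that $\nabla_j\mathrm{Fil}^i\subset\mathrm{Fil}^{i-j}$ for the Hodge filtration $\mathrm{Fil}^i=R\,\tau(M)\cap\ep^iM$. The operator $\nabla_1$ is Cartier's canonical connection on a Frobenius pullback. Transversality conditions on lattices are familiar in $p$-adic Hodge theory \cite{Ki06, GL12}. The reformulation by a grading, used in Proposition~\ref{Prop:NF}, has a counterpart in the $\mu_p$-equivariance of Breuil--Kisin modules modulo $p$ studied by Bhatt, Gee and Kisin.
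\end{rem}

\subsection{Normal forms and subquotients}\label{Sec:NF}
Let $M$ be mixed Tate with matrix $DU$. For unipotent $Y$, the matrix $Y\Delta$ is a fundamental matrix if and only if
\begin{equation}\label{Eq:Y}
U=D^{-1}YD\cdot(Y^{(1)})^{-1}.
\end{equation}
If $P$ is unipotent over $R$, then $\be P$ is again adapted. This change of basis acts by
\begin{equation}\label{Eq:Change}
U\mapsto D^{-1}P^{-1}D\cdot UP^{(1)},\qquad Y\mapsto P^{-1}Y .
\end{equation}
We use two elementary facts.
\begin{itemize}
\item[(U1)] For $c>0$, the unipotent matrices with $\|Z_{ij}\|\leq c^{n_{ij}}$ form a group. So do those with $\|Z_{ij}\|<c^{n_{ij}}$.
\item[(U2)] Suppose that a ring $R'$ containing $R$ equals $R+V$ for a subset $V$. Then every unipotent $Y$ over $R'$ is a product $PY'$ of unipotent matrices with $P_{ij}\in R$ and $Y'_{ij}\in V$.
\end{itemize}
The first holds because $n_{il}+n_{lj}=n_{ij}$. The second follows by induction on $n_{ij}$, because $(PY')_{ij}-P_{ij}-Y'_{ij}$ involves only entries with smaller $n_{ij}$.

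\begin{lem}\label{Lem:Solutions}
Let $M$ be a mixed Tate motive over $\mathcal{O}$ with matrix $DU$.
\begin{enumerate}
\item Suppose that $\|U_{ij}\|<\rho^{n_{ij}}$. Define a unipotent matrix $\Lambda$ over $K\langle t\rangle_\bF$ recursively by
\begin{equation}\label{Eq:Lambda}
\Lambda_{ij}=\sum_{l:\ n_{il}>0}\Sigma\bigl(\Omega^{n_{il}}U_{il}\Lambda_{lj}^{(1)}\bigr).
\end{equation}
Then $\Delta\Lambda$ is a fundamental matrix, and $\cP(M)$ is generated over $\kb[\tp^{\pm1}]$ by the $\Lambda_{ij}(\theta)$. If every conjugate of $U$ satisfies the same bound, then $M$ is split at infinity.
\item If $M$ is split at infinity, then (\ref{Eq:Y}) has a unipotent solution $Y$ over $\widehat{E}\langle t\rangle_\bF$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By induction the series converge and have norm less than $1$. For $X=\Delta\Lambda$, the equation $X=DUX^{(1)}$ reads $\Lambda=(\Omega^{n_{il}}U_{il})_{i,l}\,\Lambda^{(1)}$. This follows from (\ref{Eq:Lambda}), since $\Sigma(f)-\Sigma(f)^{(1)}=f$. The description of $\cP(M)$ follows from
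\begin{equation}\label{Eq:UX}
UX^{(1)}=\diag(\Omega^{w_i})\,\Lambda .
\end{equation}
The last assertion follows by applying this construction to each conjugate.

(2) The solutions of $x=DUx^{(1)}$ over $K\langle t\rangle_\bF$ form an $\bF$-space of dimension $r$. Let $V_w$ be the subspace on which all coordinates of weight greater than $w$ vanish, and let $r_w$ be the multiplicity of the weight $w$. The coordinates of weight $w$ define a map $V_w\to(\bF\Omega_0^w)^{r_w}$ with kernel $V_{w-1}$. Counting dimensions, we see that all these maps are onto.

The group $\Gal(K/\widehat{E})$ has order dividing $q-1$. It preserves $V_w$ and acts on $\Omega_0^w$ through a character with values in $\Fq^\times$. So the standard basis of $(\bF\Omega_0^w)^{r_w}$ lifts to elements of $V_w$ on which the group acts by the same character. These lifts are the columns of a fundamental matrix $X$, and $Y=X\Delta^{-1}$ is unipotent and Galois invariant.
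\end{proof}

In the rest of this subsection $N=1$, so that $R=\FF(t)[\theta]$ and $\|f\|=q^{\deg_\theta f}$ for $f\in R$. Part (1) of the next proposition extends the description of generators in \cite{GM22} from simple extensions to iterated ones.

\begin{prop}\label{Prop:NF}
Let $M$ be a mixed Tate motive over $\FF[\theta]$.
\begin{enumerate}
\item $M$ is split at infinity if and only if $\deg_\theta U_{ij}<n_{ij}$ in some adapted basis. Such a basis can be reached from any adapted basis by a change (\ref{Eq:Change}).
\item If $U$ has entries in $\FF(t)[\theta^q]$, then $M$ is transversal.
\item If $M$ is transversal and $\deg_\theta U_{ij}<n_{ij}$, then $U$ has entries in $\FF(t)[\theta^q]$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The condition is sufficient by Lemma~\ref{Lem:Solutions}(1). Conversely, take $Y$ as in Lemma~\ref{Lem:Solutions}(2). Since $\widehat{E}=\FF((1/\theta))$, every element of $\widehat{E}\langle t\rangle_\bF$ is the sum of an element of $R$ and an element of norm less than $1$. By (U2) and (\ref{Eq:Change}), we may assume that $\|Y_{ij}\|<1$. Then both $D^{-1}YD$ and $Y^{(1)}$ have $(i,j)$-entries of norm less than $q^{n_{ij}}$. So does $U$, by (\ref{Eq:Y}) and (U1).

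For (2) and (3), we grade the $\FF(t)$-space $M[\ep^{-1}]$ by $\mathbb{Z}/q\mathbb{Z}$, placing $\ep^a\tau e_i$ in degree $a$. For $j<q$, the operator $\ep^j\nabla_j$ acts in degree $a$ by the scalar $(-1)^j\binom aj$. The matrix $\bigl(\binom aj\bigr)_{0\leq a,j<q}$ is unitriangular, so these operators have the same span as the projections onto the graded pieces. Therefore
\begin{equation}\label{Eq:Graded}
M\text{ is transversal}\iff M\text{ is a graded subspace of }M[\ep^{-1}].
\end{equation}
Put $Z=U^{-1}$, so that $e_j=\sum_i\ep^{-w_j}Z_{ij}\,\tau e_i$. If $Z$ has entries in $\FF(t)[\theta^q]=\FF(t)[\ep^q]$, then each $e_j$ is homogeneous. This proves (2).

In the situation of (3), we have $\deg_\theta Z_{ij}<n_{ij}$ by (U1). Fix $j$ and $a\not\equiv0\pmod q$. Let $z_i$ be the sum of the terms of $Z_{ij}\in\FF(t)[\ep]$ whose exponents are congruent to $a$. By (\ref{Eq:Graded}), the homogeneous component $x=\sum_i\ep^{-w_j}z_i\,\tau e_i$ of $e_j$ lies in $M$. Suppose that some $z_i$ is nonzero, and take the least such $i$. Then $n_{ij}>0$, and since $DU$ is lower triangular, the $e_i$-coordinate of $x$ is $\ep^{-n_{ij}}z_i$. This is not in $R$, because $\deg_\theta z_i<n_{ij}$. Hence all $z_i$ vanish. So $Z$, and with it $U$, has entries in $\FF(t)[\theta^q]$.
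\end{proof}

\begin{prop}\label{Prop:Descent}
Let $M$ and $M'$ be mixed Tate motives over $\FF[\theta]$.
\begin{enumerate}
\item Every subquotient of $\overline{M}$ is isomorphic to $\overline{M_0}$ for a mixed Tate motive $M_0$ over $\FF[\theta]$. If $M$ is split at infinity or transversal, then so is $M_0$.
\item Every morphism $\overline{M}\to\overline{M'}$ is defined over $R$.
\end{enumerate}
\end{prop}

\begin{proof}
We first prove the following, for $n\geq1$:
\begin{equation}\label{Eq:b}
b\in\kb(t)\ \text{ and }\ Q:=b^{(1)}-\ep^nb\in R\quad\Longrightarrow\quad b\in R .
\end{equation}
Comparing degrees in $t$ shows that $b\mapsto b^{(1)}-\ep^nb$ is injective on $\kb(t)$. Hence $b$ is fixed by all automorphisms of $\kb$ over $\FF(\theta)$, so $b^{(i)}\in\FF(\theta,t)$ for some $i\geq0$. The relation $b=\ep^{-n}(b^{(1)}-Q)$ lets us lower $i$ to $0$. Write $b=f/g$ with $f,g$ coprime in $R$. Then $f^{(1)}$ and $g^{(1)}$ are coprime, so $g^{(1)}$ divides $g$. Since $\deg_\theta g^{(1)}=q\deg_\theta g$, the element $g$ is a unit. This proves (\ref{Eq:b}).

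(1) Let $V\subset\overline{M}$ be a $\tau$-stable subspace, and let $W_w$ be the $\kb(t)$-span of the $e_i$ with $w_i\leq w$. The image of $V\cap W_w$ in $W_w/W_{w-1}$ is stable under Frobenius twisting of the coordinates. So its reduced echelon basis has coordinates in $\bF$. After a block diagonal change of basis over $\bF$, these images are spanned by the $e_j$ with $j$ in some set $I$. Then $V$ has a basis
\[
e'_j=e_j+\sum_{i\notin I,\ n_{ij}>0}b_{ij}e_i\qquad(j\in I),\qquad b_{ij}\in\kb(t).
\]
Put $e'_i=e_i$ for $i\notin I$, and write $\be'=\be P$. Since $V$ is stable, the $(i,j)$-entry of $D^{-1}P^{-1}D\cdot UP^{(1)}$ vanishes for $i\notin I$ and $j\in I$. For $n_{ij}>0$, this entry is $b_{ij}^{(1)}-\ep^{n_{ij}}b_{ij}$ plus a polynomial over $R$ in the $b_{i'j'}$ and $b_{i'j'}^{(1)}$ with $n_{i'j'}<n_{ij}$. By (\ref{Eq:b}) and induction, all $b_{ij}$ lie in $R$.

Thus $\be'$ is an adapted basis of $M$. The module $M_I=\bigoplus_{j\in I}Re'_j$ and the quotient $M/M_I$ are mixed Tate, and they give $V$ and $\overline{M}/V$. The submodule $M_I[\ep^{-1}]$ has the basis $(\tau e'_j)_{j\in I}$, so it is graded. By (\ref{Eq:Graded}), transversality passes to $M_I$ and $M/M_I$. Taking solutions over $K\langle t\rangle_\bF$ is left exact and gives spaces of dimension at most the rank. Hence being split at infinity also passes to both.

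(2) Apply the proof of (1) to the graph of the morphism. We obtain a mixed Tate motive $M''\subset M\oplus M'$ whose projection to $M$ has a matrix over $R$ with determinant $b\neq0$. Compatibility with $\tau$ gives $b^{(1)}=\ep^nb$ for some $n\in\mathbb{Z}$. Degrees in $t$ force $n=0$, so $b\in\bF^\times$. The projection is therefore invertible over $R$.
\end{proof}

By Proposition~\ref{Prop:NF}, the category $\MT_m$ is closed under direct sums, tensor products and duals. By Proposition~\ref{Prop:Descent}, the functor $M\mapsto\overline{M}$ identifies it with a Tannakian subcategory of the category of rigid analytically trivial pre-$t$-motives of \cite[Thm.~3.3.15]{P08}.

\subsection{Anderson--Thakur polynomials and special values}\label{Sec:AT}
Let $\fs=(s_1,\dots,s_r)$, and let $\fQ=(Q_1,\dots,Q_r)\in\kb[t]^r$ satisfy $\|Q_j\|<\rho^{s_j}$. The associated deformation series is
\[
\sL_{\fs,\fQ}=\sum_{d_1>\cdots>d_r\geq0}(\Omega^{s_1}Q_1)^{(d_1)}\cdots(\Omega^{s_r}Q_r)^{(d_r)}=\Sigma\bigl(\Omega^{s_r}Q_r\sL_{\fs',\fQ'}^{(1)}\bigr).
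\]
Here $\fs'$ and $\fQ'$ omit the last entry, and the series of the empty index is $1$. This series is entire, and by \cite{AT09, C14} it may be evaluated termwise:
\begin{equation}\label{Eq:Value}
\tp^{\wt(\fs)}\sL_{\fs,\fQ}(\theta)=\sum_{d_1>\cdots>d_r\geq0}\frac{Q_1^{(d_1)}(\theta)\cdots Q_r^{(d_r)}(\theta)}{L_{d_1}^{s_1}\cdots L_{d_r}^{s_r}} .
\end{equation}
For $\fQ=\mathbf{u}\in\kb^r$, the right side is the Carlitz multiple polylogarithm $\Li_\fs(\mathbf{u})$.

If $\fQ\in\mathcal{O}[t]^r$, let $M_{\fs,\fQ}$ be the mixed Tate motive of rank $r+1$ with weights $w_j=s_j+\cdots+s_r$ and $w_{r+1}=0$, for which $U_{j+1,j}=Q_j$ and the other off-diagonal entries of $U$ vanish. By (\ref{Eq:Lambda}), for $i>j$ the entry $\Lambda_{ij}$ is the series attached to $(s_j,\dots,s_{i-1})$ and $(Q_j,\dots,Q_{i-1})$. In particular $\Lambda_{r+1,1}=\sL_{\fs,\fQ}$.

Put $G_i=\prod_{j=1}^i(t^{q^i}-\theta^{q^j})$, so that $\|G_i\|=\rho^{q^i-1}$. The Anderson--Thakur polynomials $H_n\in A[t]$ are given by
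\[
\sum_{n\geq0}\frac{H_n}{\Gamma_{n+1}|_{\theta=t}}x^n=\Bigl(1-\sum_{i\geq0}\frac{G_i}{D_i|_{\theta=t}}x^{q^i}\Bigr)^{-1}.
\]
This formula shows that
\begin{equation}\label{Eq:H}
H_n\in\Fq[t,\theta^q],\qquad\|H_n\|\leq\rho^n,\qquad H_0=\cdots=H_{q-1}=1 .
\end{equation}
The \emph{Anderson--Thakur motives of level $(1,m)$} are the $M_{\fs,\fQ}$ with $Q_j=\gamma_jH_{s_j-1}$ and $\gamma_j\in\FF$.

Write $S_d(s;\varphi)=\sum_{a\in A_{d+}}\varphi(a)a^{-s}$. By \cite{AT90} we have $H_{s-1}^{(d)}(\theta)/L_d^s=\Gamma_sS_d(s;1)$. So for these $\fQ$, formula (\ref{Eq:Value}) gives
\begin{equation}\label{Eq:AT}
\tp^{\wt(\fs)}\sL_{\fs,\fQ}(\theta)=\Gamma_{s_1}\cdots\Gamma_{s_r}\,\zeta_A(\fs;\boldsymbol{\varphi}),\qquad\varphi_j(a)=\gamma_j^{q^{\deg a}} .
\end{equation}
By Moore's determinant, the functions $a\mapsto\gamma^{q^{\deg a}}$ with $\gamma\in\FF$ span all functions of level $(1,m)$.

For general $N$ we use Anderson's log-algebraicity theorem.

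\begin{thm}[{\cite[Thm.~3, Prop.~8]{A96}}]\label{Thm:LogAlg}
For each $l\geq0$ there are $P_0,\dots,P_J\in A[x]$ such that
\[
\sum_{a\in A_{d+}}\frac{C_a(x)^l}{a}=\sum_{j=0}^{\min(d,J)}\frac{P_j(x)^{q^{d-j}}}{L_{d-j}}\qquad\text{for all }d\geq0 .
\]
For $l=0$ the sum equals $1/L_d$, and for $l=1$ it equals $x^{q^d}/L_d$.
\end{thm}

\begin{lem}\label{Lem:Algebra}
$\Zb_{N,m}$ is an algebra. It contains $\Li_\fs(\gamma_1\lambda^{i_1},\dots,\gamma_r\lambda^{i_r})$ whenever $\gamma_j\in\FF$ and $0\leq i_j\leq s_j$.
\end{lem}

\begin{proof}
We follow the method of \cite{Th10}. All functions below have level $(N,m)$. Let $\mathcal{T}_w$ be the $\kb$-span of the sequences
\[
d\mapsto\sum_{d>d_1>\cdots>d_r\geq0}S_{d_1}(s_1;\varphi_1)\cdots S_{d_r}(s_r;\varphi_r),\qquad\wt(\fs)=w,
\]
so that $\mathcal{T}_0$ consists of the constants. For $w\geq1$, let $\mathcal{D}_w$ be the span of the sequences $d\mapsto S_d(s;\varphi)x_d$ with $1\leq s\leq w$ and $x\in\mathcal{T}_{w-s}$. Then $\mathcal{T}_w$ consists of the sequences of partial sums of elements of $\mathcal{D}_w$.

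First, $S_d(s;\varphi)S_d(s';\varphi')$ lies in $\mathcal{D}_{s+s'}$. In this sum over $a,b\in A_{d+}$, the terms with $a=b$ give $S_d(s+s';\varphi\varphi')$. For $a\neq b$, write $a-b=ch$ with $c\in\Fq^\times$ and $h$ monic of degree less than $d$. By partial fractions, $a^{-s}b^{-s'}$ is a fixed integral combination of the terms $a^{-i}(ch)^{-j}$ and $b^{-i}(ch)^{-j}$ with $i,j\geq1$ and $i+j=s+s'$. For fixed $c$, the coefficient $\varphi(a)\varphi'(b)$ is a sum of products of a function of $a$ and a function of $h$, both of level $(N,m)$. The same holds with $b$ in place of $a$. Summing over $(a,c,h)$ or $(b,c,h)$ proves the claim.

Induction on $w+w'$ now gives, in this order,
\[
\mathcal{D}_w\mathcal{T}_{w'}\subset\mathcal{D}_{w+w'},\qquad\mathcal{D}_w\mathcal{D}_{w'}\subset\mathcal{D}_{w+w'},\qquad\mathcal{T}_w\mathcal{T}_{w'}\subset\mathcal{T}_{w+w'} .
\]
The first inclusion uses the third in smaller weight. The second also uses the claim and the first. The third follows from the other two by expanding $x_{d+1}y_{d+1}-x_dy_d$. Letting $d\to\infty$, we see that $\Zb_{N,m}$ is an algebra.

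By Theorem~\ref{Thm:LogAlg}, the sequences $\gamma^{q^d}/L_d$ and $(\gamma\lambda)^{q^d}/L_d$ lie in $\mathcal{D}_1$. Hence $(\gamma\lambda^i)^{q^d}/L_d^s$ lies in $\mathcal{D}_s$ for $0\leq i\leq s$. By the first inclusion, the truncations of the given polylogarithm lie in $\mathcal{T}_{\wt(\fs)}$.
\end{proof}

\section{The main result and applications}

\subsection{Main Theorem}\label{Sec:Main}
Let $\cR_w\subset K\langle t\rangle$ be the $\Fq[t]$-span of $1$ and the series $\sL_{\fs,\mathbf{u}}$ with $\wt(\fs)\leq w$ and $u_j=\gamma_j\lambda^{i_j}$, where $\gamma_j\in\FF$ and $0\leq i_j\leq s_j$. Put $\cR=\bigcup_w\cR_w$. Multiplying two series and ordering the summation indices gives $\cR_w\cR_{w'}\subset\cR_{w+w'}$. By Lemma~\ref{Lem:Algebra}, evaluation at $\theta$ maps $\cR_\bF$ into $\Zb_{N,m}$.

For $n\geq1$, let $\cA_n$ be the $\Fq[t]$-span of the monomials
\[
\gamma\lambda^i\theta^{qj}\qquad\text{with }\gamma\in\FF,\quad i,j\geq0,\quad(q-1)j<n,\quad i+(q-1)j\leq n .
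\]
Its elements have norm less than $\rho^n$. The next proposition is the key step. At the level of special values, its part (3) is known from \cite{ND21, CCM23, IKLNP24} for MZVs and AMZVs.

\begin{prop}\label{Prop:Key}
The following hold.
\begin{enumerate}
\item If $f\in\cR_w$ and $Q\in\cA_n$, then $\Sigma(\Omega^nQf^{(1)})\in\cR_{w+n}$.
\item Let $M$ be mixed Tate with matrix $DU$. If $U_{ij}\in\cA_{n_{ij}}$, then $\Lambda$ has entries in $\cR$. If $U_{ij}\in(\cA_{n_{ij}})_\bF$, then $\cP(M)\subset\Zb_{N,m}$.
\item If $N=1$, then $\cR$ is spanned over $\Fq[t]$ by $1$ and the $\sL_{\fs,\boldsymbol{\gamma}}$ with all $\gamma_j\in\FF$ and all $s_j\leq q$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $\eta=\ep^q\Omega^{q-1}=\ep\Omega_0^{q-1}$. Then
\[
\eta^{(1)}=(t-\theta^q)\Omega^{q-1},\qquad\eta-\eta^{(1)}=(t^q-t)\Omega^{q-1}.
\]
The product formula for $\Omega$ gives $\|\eta-1\|<1$. Summing the twists of the second identity, we obtain
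\begin{equation}\label{Eq:eta}
\eta=1+(t^q-t)\,\Sigma(\Omega^{q-1})\in\cR_{q-1}.
\end{equation}
At $t=\theta$ this is Carlitz's evaluation of $\zeta_A(q-1)$.

Expanding powers of $\theta^q$ in powers of $t-\theta^q$, we may assume that $Q=\gamma\lambda^i(t-\theta^q)^j$, where $s:=n-(q-1)j$ satisfies $s\geq1$ and $s\geq i$. Then
\[
\Omega^nQf^{(1)}=\Omega^s\gamma\lambda^i\,(\eta^jf)^{(1)},
\]
and $\eta^jf\in\cR_{w+n-s}$ by (\ref{Eq:eta}). The recursion for $\sL_{\fs,\mathbf{u}}$ now proves (1).

(2) By (1) and (\ref{Eq:Lambda}), the entries of $\Lambda$ lie in $\cR$ in the first case and in $\cR_\bF$ in the second. Apply Lemmas~\ref{Lem:Solutions}(1) and~\ref{Lem:Algebra}.

(3) Put $\kappa=\Omega_0^q$. Then $\|\kappa\|<1$ and $\kappa^{(1)}=\Omega^q$, so $\kappa=\Sigma((\ep^q-1)\Omega^q)$. Since $\ep^q-1\in\cA_q$, part (1) gives $\kappa\in\cR_q$.

We show by induction on $w$ that $\cR_w$ lies in the asserted span. Consider $\Sigma(\Omega^n\gamma f^{(1)})$ with $n\geq1$ and $f\in\cR_{w-n}$. If $n>q$, it equals $\Sigma(\Omega^{n-q}\gamma(\kappa f)^{(1)})$, and $\kappa f\in\cR_{w-(n-q)}$. Repeating this step, we may assume that $1\leq n\leq q$. The induction hypothesis applied to $f$ finishes the proof.
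\end{proof}

\begin{thm}\label{Thm:Main}
For a uniformizable $t$-motive $M$ over $\kb$, the following are equivalent.
\begin{enumerate}
\item $\cP(M)\subset\Zb_{1,m}$.
\item $\overline{M}$ is a subquotient of $\overline{M'}$ for a direct sum $M'$ of twists of Anderson--Thakur motives of level $(1,m)$.
\item $\overline{M}\cong\overline{M_0}$ for some $M_0\in\MT_m$.
\end{enumerate}
Moreover, $\Zb_{1,m}$ is the union of the algebras $\cP(M_0)$ with $M_0\in\MT_m$.
\end{thm}

\begin{proof}
$(2)\Rightarrow(3)$. By (\ref{Eq:H}), Lemma~\ref{Lem:Solutions}(1) and Proposition~\ref{Prop:NF}(2), the Anderson--Thakur motives lie in $\MT_m$. So does $M'$, and Proposition~\ref{Prop:Descent}(1) applies.

$(3)\Rightarrow(1)$. By Proposition~\ref{Prop:NF}, the motive $M_0$ has an adapted basis with $U_{ij}\in\FF(t)[\theta^q]$ and $\deg_\theta U_{ij}<n_{ij}$. Then $U_{ij}\in(\cA_{n_{ij}})_\bF$. Proposition~\ref{Prop:Key}(2) gives $\cP(M)=\cP(M_0)\subset\Zb_{1,m}$.

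$(1)\Rightarrow(2)$. Let $X$ be a fundamental matrix of $M$. By (\ref{Eq:AT}) and (\ref{Eq:UX}), there is a direct sum $M'$ of twists of Anderson--Thakur motives, with fundamental matrix $X'$, such that every entry of $X^{(1)}(\theta)$ is a $\kb$-linear combination of the entries of $X'^{(1)}(\theta)$. After tensoring $M$ and $M'$ with the same power of $C$ and clearing denominators, we may assume that the matrices of $\tau$ are polynomial and that $X$ and $X'$ have entries in $\mathbb{T}$.

Stack all columns of $X^{(1)}$ and $X'^{(1)}$ into one vector $\psi$. It satisfies the hypotheses of Theorem~\ref{Thm:ABP} for a block diagonal matrix. Over the local ring $\kb[t]_{(\ep)}$, let $V$ be the module spanned by the entries of $\psi$, and let $V'$ be the module spanned by the entries of $X'^{(1)}$. Lifting the linear relations above by Theorem~\ref{Thm:ABP}, we find that $V=V'+\ep V$. By Nakayama's lemma, $V=V'$.

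Let $\langle X\rangle$ be the $\kb(t)$-span of the entries of $X$, or equivalently of $X^{(1)}$. We let $\tau$ act on it by Frobenius twisting. We have just shown that $\langle X\rangle\subset\langle X'\rangle$. For each column $x$ of $X$, the element $\be x$ is $\tau$-invariant, so $e_i^\vee\mapsto x_i$ is a morphism $\overline{M}^\vee\to\langle X\rangle$. The images of these $r$ morphisms span $\langle X\rangle$. Their kernels have trivial intersection, since $\det X\neq0$. The same holds for $M'$. Thus $\overline{M}^\vee$ embeds in $\langle X'\rangle^{\oplus r}$, which is a quotient of a direct sum of copies of $\overline{M'}^\vee$. Dualizing gives (2).

The final assertion follows from (\ref{Eq:AT}) and the implications already proved.
\end{proof}

\begin{eg}\label{Ex:Li}
Let $u\in A$ with $\deg u<n$. We claim that
\[
\Li_n(u)\in\Zb_{1,1}\iff u\text{ is a $q$-th power in }A .
\]
The algebra $\cP(M_{(n),(u)})$ is generated by $\Li_n(u)$. By Theorem~\ref{Thm:Main} and Proposition~\ref{Prop:Descent}(2), it lies in $\Zb_{1,1}$ exactly when $M_{(n),(u)}$ belongs to $\MT_1$. By Proposition~\ref{Prop:NF}, this means that $u\in\Fq[\theta^q]$. For instance, $\Li_2(\theta)$ is not a linear combination of MZVs over $\kb[\tp^{\pm1}]$, whereas its $q$-th power $\Li_{2q}(\theta^q)$ is. So transversality cannot be omitted from the main theorem.
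\end{eg}

\subsection{Some applications}\label{Sec:App}
We begin with the extension groups.

\begin{proof}[Proof of Corollary~\ref{Cor:Ext}]
An extension of $C^{\otimes n}$ by $\mathbf{1}$ in $\MT_m$ has a matrix $\left(\begin{smallmatrix}\ep^n&0\\Q&1\end{smallmatrix}\right)$ with $Q\in R$. By (\ref{Eq:Change}), its class is that of $Q$ modulo the coboundaries $b^{(1)}-\ep^nb$ with $b\in R$. By Proposition~\ref{Prop:NF}, the group $\Ext^1_{\MT_m}(C^{\otimes n},\mathbf{1})$ is the quotient of
\[
V=\{Q\in\FF(t)[\theta^q]:\deg_\theta Q<n\}
\]
by the coboundaries of degree less than $n$. These all lie in $V$, because the trivial extension is transversal. The $\bF$-dimension of $V$ is $m\lceil n/q\rceil$.

If $b\neq0$ has a coboundary of degree less than $n$, then the leading terms of $b^{(1)}$ and $\ep^nb$ cancel. So $(q-1)\deg_\theta b=n$, and the leading coefficient $\beta$ of $b$ satisfies $\beta^{(1)}=(-1)^n\beta=\beta$. Hence these coboundaries form an $\bF$-space of dimension at most one, which is zero unless $q-1$ divides $n$. If $q-1$ divides $n$, then $\Omega_0^{-n}$ lies in $k_\infty\langle t\rangle$, has norm greater than $1$, and is killed by $b\mapsto b^{(1)}-\ep^nb$. Its polynomial part in $\theta$ therefore has a nonzero coboundary of degree less than $n$. This proves the formula for $h_n$. Finally,
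\[
\sum_{n\geq1}h_nx^n=\frac{mx}{(1-x)(1-x^q)}-\frac{x^{q-1}}{1-x^{q-1}},
\]
and the identity with (\ref{Eq:Todd}) follows.
\end{proof}

Next we let the level be arbitrary. If $M$ is mixed Tate with matrix $DU$ and fundamental matrix $X$, let $M^{[\nu]}$ be the mixed Tate motive with matrix $D^{[\nu]}U^{[\nu]}$. It has weights $q^\nu w_i$ and fundamental matrix $X^{[\nu]}$. Hence $\cP(M^{[\nu]})$ contains the $q^\nu$-th power of every element of $\cP(M)$.

\begin{proof}[Proof of Theorem~\ref{Thm:Level}]
It suffices to find an exponent for each inclusion separately.

\emph{Step 1: from periods to multizeta values.}
Give $E_\infty=E\otimes_kk_\infty$ the maximum of the absolute values at the infinite places. Let $1,\lambda,\dots,\lambda^{h-1}$ be the power basis of $\mathcal{O}$ over $\FF[\theta]$. The ring $\mathcal{O}$ is cocompact in $E_\infty$, and all norms on a finite-dimensional $k_\infty$-space are equivalent. So there is a constant $c\geq0$, depending only on the level, with the following properties.
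\begin{itemize}
\item[(a)] Every element of $E_\infty\langle t\rangle_\bF$ is the sum of an element of $R$ and an element of norm at most $q^c$.
\item[(b)] If $f=\sum_{l<h}f_l\lambda^l$ with $f_l\in\FF(t)[\theta]$, then $\|f_l\|\leq q^c\|f\|$.
\end{itemize}
Choose $\nu$ with $q^\nu\geq qh+(q^2-1)c$.

Let $M$ be mixed Tate over $\mathcal{O}$ and split at infinity, with weight differences $n_{ij}$. Apply Lemma~\ref{Lem:Solutions}(2) to one conjugate of $M$ for each infinite place. This gives a unipotent solution $Y$ of (\ref{Eq:Y}) over $E_\infty\langle t\rangle_\bF$, and $Y^{[\nu]}$ is such a solution for $M^{[\nu]}$. By (a) and (U2), a change of basis of $M^{[\nu]}$ replaces $Y^{[\nu]}$ by a matrix $Y'$ with $\|Y'_{ij}\|\leq q^c$. Let $D^{[\nu]}U'$ be the new matrix of $\tau$.

The $(i,j)$-entries of $(D^{[\nu]})^{-1}Y'D^{[\nu]}$ and of $Y'^{(1)}$ have norm at most $q^{(q^\nu+qc)n_{ij}}$. By (\ref{Eq:Y}) and (U1), so does $U'_{ij}$. By (b), the entry $U'_{ij}$ is an $\bF$-linear combination of monomials $\gamma\lambda^l\theta^a$ with $l<h$ and $a\leq(q^\nu+(q+1)c)n_{ij}$. For these exponents,
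\[
ql+(q-1)a<\bigl(qh+(q-1)q^\nu+(q^2-1)c\bigr)n_{ij}\leq q^{\nu+1}n_{ij}.
\]
Therefore $(U'_{ij})^q\in(\cA_{q^{\nu+1}n_{ij}})_\bF$. The motive $M^{[\nu+1]}$ has the matrix $D^{[\nu+1]}U'^{[1]}$, so Proposition~\ref{Prop:Key}(2) gives $\cP(M^{[\nu+1]})\subset\Zb_{N,m}$. This proves the first inclusion, with exponent $q^{\nu+1}$.

\emph{Step 2: from multizeta values to periods.}
Put $\delta=\deg N$. Now choose $\nu\geq\delta$ to be at least as large as the integers $J$ of Theorem~\ref{Thm:LogAlg} for $0\leq l<q^\delta$. Call $u\in\kb$ \emph{$n$-small} if $u^{q^\nu}\in\mathcal{O}$ and all conjugates of $u$ over $k$ have absolute value less than $\rho^n$. Let $\mathcal{B}_n$ be the $\kb$-span of the sequences $(u^{q^d}/L_d^n)_{d\geq\delta}$ with $u$ $n$-small. Define $\mathcal{B}_n^+$ in the same way, but allowing absolute values equal to $\rho^n$. Then $\mathcal{B}_n\mathcal{B}^+_{n'}\subset\mathcal{B}_{n+n'}$. We claim that
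\begin{equation}\label{Eq:Claim}
(S_d(s;\varphi))_{d\geq\delta}\in\mathcal{B}_s\qquad\text{for all $s\geq1$ and all $\varphi$ of level $(N,m)$.}
\end{equation}
Multiplication by $\gamma^{q^d}$ preserves $\mathcal{B}_s$ for $\gamma\in\FF$. So we may assume that $\varphi(a)$ depends only on $a$ modulo $N$.

Let $s=1$. The values $C_a(\lambda)$ are distinct for distinct classes modulo $N$, so it suffices to treat $\varphi(a)=C_a(\lambda)^l$ with $0\leq l<q^\delta$. Theorem~\ref{Thm:LogAlg} gives $S_d(1;\varphi)=Q^{(d)}(\theta)/L_d$, where
\[
Q=\sum_{j=0}^JP_j(\lambda)^{(-j)}\prod_{i=0}^{j-1}\ep^{(-i)} .
\]
Write $Q=\sum_iu_it^i$, so that $u_i^{q^\nu}\in\mathcal{O}$ and $Q^{(d)}(\theta)=\sum_iu_i^{q^d}\theta^i$. We may assume that $Q\neq0$. For large $d$, this sum is dominated by the term with the largest $i$ such that $|u_i|=\|Q\|$. Thus $|Q^{(d)}(\theta)|\geq\|Q\|^{q^d}$. Since $|L_d|=\rho^{q^d-1}$ and $S_d(1;\varphi)\to0$, we get $\|Q\|<\rho$. The same argument applies to each conjugate of $\lambda$. So all $u_i$ are $1$-small, which proves (\ref{Eq:Claim}) for $s=1$.

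For general $s$, let $\varphi$ be the indicator function of a class modulo $N$. For $d\geq\delta$, the elements of $A_{d+}$ in this class form a coset $z+W$, where $W=\{Na:\deg a<d-\delta\}$. Put
\[
e_W(x)=x\prod_{0\neq y\in W}(1-x/y)=\sum_i\alpha_i(d)x^{q^i}.
\]
As in the theory of Goss polynomials, logarithmic differentiation gives
\begin{equation}\label{Eq:Goss}
\sum_{s\geq1}S_d(s;\varphi)x^{s-1}=\frac{1}{e_W(z-x)}=\frac{S_d(1;\varphi)}{1-S_d(1;\varphi)e_W(x)} .
\end{equation}
Carlitz's formula \cite[Thm.~3.1.5]{Go96} says that $\alpha_i(d)=N^{1-q^i}L_{d-\delta}/(D_iL_{d-\delta-i}^{q^i})$ for $i\leq d-\delta$, and $\alpha_i(d)=0$ otherwise. In both cases this can be written as
\[
\alpha_i(d)=\frac{N^{1-q^i}}{D_i}\cdot\frac{Q_i^{(d)}(\theta)}{L_d^{q^i-1}},\qquad Q_i=G_i^{(-\delta)}\prod_{j=0}^{\delta-1}\bigl(\ep^{(-j)}\bigr)^{q^i-1}.
\]
The series $\Omega^{q^i-1}Q_i=(\Omega^{q^i-1}G_i)^{(-\delta)}$ has norm $1$, and $Q_i$ has coefficients in $A^{1/q^\delta}$. Hence $\alpha_i\in\mathcal{B}^+_{q^i-1}$. Comparing coefficients in (\ref{Eq:Goss}) proves (\ref{Eq:Claim}).

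Consider $r$ sequences in $\kb$ that tend to $0$, and form the iterated sums of the first $j$ of them for $0\leq j\leq r$. The $\kb$-span of these sums is the same whether we sum over $d_1>\cdots>d_j\geq0$ or over $d_1>\cdots>d_j\geq\delta$. Indeed, separating the indices below $\delta$ relates the two families by a unitriangular matrix over $\kb$. So (\ref{Eq:Claim}) shows that $\Zb_{N,m}$ lies in the $\kb[\tp^{\pm1}]$-span of $1$ and the values $\Li_\fs(\mathbf{u})$ in which each $u_j$ is $s_j$-small. For such a value,
\[
\Li_\fs(\mathbf{u})^{q^\nu}=\Li_{q^\nu\fs}(\mathbf{u}^{[\nu]})\in\cP\bigl(M_{q^\nu\fs,\mathbf{u}^{[\nu]}}\bigr).
\]
This motive is defined over $\mathcal{O}$, and it is split at infinity by Lemma~\ref{Lem:Solutions}(1).
\end{proof}

Finally we turn to Galois representations, and we take $N=m=1$. Let $v\in\Fq[t]$ be monic and irreducible of degree $\delta$, and put $\fp=v(\theta)$ and $\FF_v=\Fq[t]/(v)$. Let $\Phi\in\Mat_r(A[t])$ have a power of $\ep$ as its determinant. Since $\ep$ is a unit in $A[1/\fp][t]/(v^n)$, the equation $x=\Phi x^{(1)}$ modulo $v^n$ defines a finite \'etale scheme over $A[1/\fp]$. Its solutions in $(\kb[t]/(v^n))^r$ form a free $\Fq[t]/(v^n)$-module of rank $r$. This is the Galois representation of the motive modulo $v^n$. It cuts out the field $k(\Phi,v^n)$ generated by the coefficients of the solutions.

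We recall three facts about $k(\lambda_\fp)$; see \cite[Ch.~7]{Go96}. It is Galois of degree $q^\delta-1$ over $k$, it is unramified at the finite places other than $\fp$, and its closure in $\mathbb{C}_\infty$ is $K$. Let $\xi$ be the reduction of $\Omega_0$ modulo $v$. The equation $(\xi^{-1})^{(1)}+\theta\xi^{-1}=t\xi^{-1}$ shows that the coefficients of $\xi^{-1}$ are $\fp$-torsion points of the Carlitz module. Hence $k(\ep,v)=k(\lambda_\fp)$, and $g(\xi)=\chi(g)\xi$ defines an isomorphism $\chi:\Gal(k(\lambda_\fp)/k)\to\FF_v^\times$.

\begin{proof}[Proof of Theorem~\ref{Thm:Ihara}]
Let $\mathfrak{M}$ be the maximal extension in the statement. It is Galois over $k$. We show that $\mathfrak{K}_n\subset\mathfrak{M}\subset\mathfrak{K}_1$, which suffices because $\mathfrak{K}_1\subset\mathfrak{K}_n$.

Let $\Phi$ be the matrix of an Anderson--Thakur motive. Its fundamental matrix $\Delta\Lambda$ is invertible over $K\langle t\rangle$, and $K\langle t\rangle/(v^n)=K[t]/(v^n)$. The reduced columns form a basis of the solutions modulo $v^n$. In this basis the Galois action is triangular, and its diagonal entries modulo $v$ are powers of $\chi$. Thus $k(\Phi,v^n)k(\lambda_\fp)$ is a $p$-extension of $k(\lambda_\fp)$, unramified at the finite places outside $\fp$. It is Galois over $k$ and contained in $K$, so all infinite places of $k(\lambda_\fp)$ split completely in it. This proves $\mathfrak{K}_n\subset\mathfrak{M}$. The index $\fs=(1)$ shows that $k(\lambda_\fp)\subset\mathfrak{K}_1$.

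Conversely, let $k'/k$ be finite Galois with $k(\lambda_\fp)\subset k'\subset\mathfrak{M}$. Put $G=\Gal(k'/k)$, and let $\varrho:G\to\GL_r(\FF_v)$ be a faithful representation. We lift $\varrho$ to a mixed Tate motive over $A$ and then apply Proposition~\ref{Prop:Key}.

\emph{Step 1: a triangular equation for $\varrho$.}
The kernel of $\chi$ on $G$ is a normal $p$-subgroup, so the simple $\FF_v[G]$-modules are the powers of $\chi$. The decomposition group $G_\infty=\Gal(K/k_\infty)$ has order $q-1$. We may therefore assume that $\varrho$ is lower triangular with diagonal entries $\chi^{w_i}$, for integers $w_i$ not yet ordered, and that $\varrho(G_\infty)$ is diagonal.

Let $B$ be the integral closure of $A[1/\fp]$ in $k'$. It is a Galois \'etale extension of $A[1/\fp]$, so taking $G$-invariants is exact on $B$-modules with a semilinear action. Let $G$ act on rows over $B\otimes_{\Fq}\FF_v$ by $x\mapsto g(x)\varrho(g)^{-1}$. The rows supported on the first $i$ coordinates form a stable submodule. By exactness, it contains an invariant row with $i$-th coordinate $\xi^{w_i}$. These rows form an invertible lower triangular matrix $X$ with
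\[
g(X)=X\varrho(g)\qquad(g\in G).
\]
Put $Y=X\diag(\xi^{-w_i})$ and $U=D^{-1}X(X^{(1)})^{-1}$. Both are lower unitriangular, and they satisfy (\ref{Eq:Y}) modulo $v$. The matrix $U$ is $G$-invariant, so it has entries in $\FF_v[\theta,1/\fp]$. The matrix $Y$ is $G_\infty$-invariant, so it has entries in $\FF_v((1/\theta))$.

\emph{Step 2: lifting to a motive over $A$.}
Modulo $v$, the $\delta$-fold twist is the $q^\delta$-th power map. Hence
\[
f:=\xi^{1-q^\delta}=\prod_{j=0}^{\delta-1}(t-\theta^{q^j})\in\FF_v[\theta].
\]
This polynomial is a unit in $\FF_v[\theta,1/\fp]$. Both $f$ and $f^{(1)}=\ep^{q^\delta-1}f$ are divisible by $\fp$.

Replace $X$ by $\diag(f^{-\mu_i})X$ and $w_i$ by $w_i+(q^\delta-1)\mu_i$, for integers $\mu_i$. This preserves all conclusions of Step 1 and multiplies $U_{ij}$ by $(f^{(1)})^{\mu_j-\mu_i}$. Taking $\mu_r$ and all differences $\mu_i-\mu_{i+1}$ large, we may assume that $w_1>\cdots>w_r\geq0$ and that $U$ has entries in $\FF_v[\theta]$.

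The proof of Proposition~\ref{Prop:NF}(1) now applies to
\[
\FF_v((1/\theta))=\FF_v[\theta]\oplus\theta^{-1}\FF_v[[1/\theta]].
\]
So after a unipotent change of basis over $\FF_v[\theta]$, we have $\deg_\theta U_{ij}<n_{ij}$. Lift $U$ to a unipotent matrix $\widetilde{U}$ over $A[t]$ with the same degree bounds. The columns of $X$ form a basis of the solutions for $D\widetilde{U}$ modulo $v$. Since $\varrho$ is faithful, $k(D\widetilde{U},v)=k'$.

\emph{Step 3: comparison with the Anderson--Thakur motives.}
Let $\Delta\Lambda\in\GL_r(K\langle t\rangle)$ be the fundamental matrix of $D\widetilde{U}$ given by Lemma~\ref{Lem:Solutions}(1). Then $k'$ is generated over $k(\lambda_\fp)$ by the coefficients of $\Lambda$ modulo $v$. The matrix $\Lambda^{[1]}$ satisfies (\ref{Eq:Lambda}) for $\widetilde{U}^{[1]}$ and the weights $qw_i$, and we have $\widetilde{U}_{ij}^{\,q}\in\cA_{qn_{ij}}$. By Proposition~\ref{Prop:Key}(2) and (3), each $\Lambda_{ij}^q$ is an $\Fq[t]$-linear combination of $1$ and series $\sL_{\fs,(1,\dots,1)}$ with all $s_j\leq q$. By (\ref{Eq:H}), each of these series is an entry of the fundamental matrix of an Anderson--Thakur motive. So $\Lambda_{ij}^q$ modulo $v$ lies in $\mathfrak{K}_1\otimes_{\Fq}\FF_v$.

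The $q$-th power map is an $\Fq$-linear bijection of $\FF_v$. It follows that the $q$-th powers of the coefficients of $\Lambda$ modulo $v$ lie in $\mathfrak{K}_1$. These coefficients are separable over $k$, so they lie in $\mathfrak{K}_1$ themselves. Hence $k'\subset\mathfrak{K}_1$.
\end{proof}

\begin{rem}
Example~\ref{Ex:Li} shows that one cannot always take $\nu=0$ in Theorem~\ref{Thm:Level}. For $N=1$, Theorem~\ref{Thm:Main} removes the inseparability exactly. For $N\neq1$, we have determined $\Zb_{N,m}$ only up to a purely inseparable extension of bounded exponent, and we do not know the exact condition that should replace transversality. An interpretation of multiple Dirichlet--Goss $L$-values by logarithms, related to Step 2 in the proof of Theorem~\ref{Thm:Level}, was given by Gezmi\c{s} \cite{Ge19}.
\end{rem}

\end{document}
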